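\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Sample}{\textsc{Sample}}
\newcommand{\PackCover}{\textsc{PackCover}}
\newcommand{\Intersect}{\textsc{Intersect}}
\newcommand{\fail}{\textsc{fail}}

\title{Near-optimal Approximate Packing and Covering\\ with Membership Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We determine, up to logarithmic factors, how many membership queries are needed to optimize over a down-closed convex body in $\R^n_{\ge0}$. We give a randomized algorithm that maximizes a linear function, or any nonnegative monotone concave function, over such a body to within a factor $1-\eps$ using $\Ot(n/\eps^2)$ queries. The best previous bound was the $\Ot(n^2)$ of Lee, Sidford and Vempala (COLT 2018), which Vempala (2026) showed to be nearly optimal for general convex bodies. We also prove a lower bound of $\widetilde\Omega(n\min\{n,\eps^{-2}\})$. Thus the better of the two algorithms is nearly optimal at every accuracy.

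The upper bound extends to finding a point in the intersection of a down-closed and an up-closed convex set, both given by membership oracles. A variant of the method computes a $(1-\eps)$-approximate solution to weighted polymatroid intersection with $\Ot(n/\eps^2)$ evaluations of the rank functions.

\section{Introduction}

A \emph{membership oracle} for a convex body $K\subseteq\R^n$ takes a point $x$ and reports whether $x\in K$. This is the weakest of the standard ways to access a body, and it is all that one has when feasibility is decided by a simulation or an experiment. It is a classical theorem that polynomially many such queries suffice to optimize a linear function over $K$, given balls inside and around it \cite{YN76,GLS88}. The best known bound is $\Ot(n^2)$ queries \cite{LSV18},\footnote{The notation $\Ot$, $\widetilde\Omega$, $\widetilde\Theta$ suppresses factors polylogarithmic in $n$, $1/\eps$, and the parameters $R/r$, $k$, $M$ introduced below.} and Vempala \cite{Vem26} recently proved a nearly quadratic lower bound. A substantially faster algorithm must therefore use some structure of $K$.

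One of the most common structures is monotonicity. We call a convex body $K\subseteq\R^n_{\ge0}$ a \emph{packing body} if $0\le y\le x\in K$ implies $y\in K$. These are also known as down-monotone or anti-blocking bodies \cite{Ful71,GLS88}. They include the feasible regions of bounded packing linear programs, polymatroids, stable set polytopes, capacity regions of networks, and the nonnegative parts of unit balls of monotone norms. Symmetrically, a closed convex set $L\subseteq\R^n_{\ge0}$ is a \emph{covering set} if $y\ge x\in L$ implies $y\in L$.

When the constraints are written down, monotonicity is known to help: packing and covering programs can be approximated in nearly linear time, whatever the magnitudes of their coefficients \cite{You01,GK07,KY14}. These algorithms do not transfer to the oracle model. Even a box has $n$ facets to discover, and the standard way to extract one violated constraint from a membership oracle takes $\Ot(n)$ queries. We are not aware of any earlier subquadratic bound for packing bodies, even for a constant factor approximation. In this paper we show that nearly linearly many queries suffice, and we find the optimal dependence on the accuracy.

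\paragraph{Polymatroid intersection:} The same quadratic barrier appears in combinatorial optimization. For a monotone submodular function $f$ on $[n]$ with $f(\emptyset)=0$, the polymatroid
\[ P(f)=\Big\{x\in\R^n_{\ge0}: \sum_{i\in S}x_i\le f(S)\text{ for all }S\subseteq[n]\Big\} \]
is down-closed. Maximizing a linear function over $P(f_1)\cap P(f_2)$ generalizes weighted matroid intersection and weighted bipartite matching \cite{Edm70}, and cutting plane methods solve it with $\Ot(n^2)$ evaluations of $f_1,f_2$ \cite{LSW15}. Here testing membership is itself a submodular minimization problem, so an oracle algorithm cannot be applied as a black box. We show that our method nevertheless gives a nearly linear bound.

\subsection{Our results}

A packing body is always supplied with numbers $0<r\le R$ such that $[0,r]^n\subseteq K\subseteq[0,R]^n$. We assume $n\ge2$ and $\eps\in(0,1)$.

\begin{theorem}[Nearly linear optimization over packing bodies]\label{thm:opt}
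Let $K$ be a packing body and let $U:\R^n_{\ge0}\to\R_{\ge0}$ be continuous, nondecreasing and concave. There is an algorithm that, with probability at least $1-1/n$, returns $x\in K$ with
\[ U(x)\ge(1-\eps)\max_{y\in K}U(y). \]
It uses $O\big(n\eps^{-2}\log^4(n/\eps)+n\log\log(4R/r)\big)$ membership queries and evaluations of $U$.
\end{theorem}

This covers every linear objective, since negative coefficients can be replaced by zero and the corresponding coordinates of the output set to zero. For example, if a norm does not depend on the signs of the coordinates, its dual norm can be approximated at a given point from $\Ot(n/\eps^2)$ evaluations of the norm. We derive \cref{thm:opt} from an oracle version of mixed packing and covering, in which both sets are unknown.

\begin{theorem}[Mixed packing and covering with oracles]\label{thm:mixed}
Given membership oracles for a packing body $K$ and a covering set $L$, there is an algorithm that returns either a point of $L\cap(1+\eps)K$ or \fail. If $K\cap L\ne\emptyset$, it returns a point with probability at least $1/2$. Its expected number of queries is $O\big(n\eps^{-2}\log^2(n/\eps)+n\log\log(4R/r)\big)$.
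\end{theorem}

The factor $\eps^{-2}$ cannot be improved until it reaches roughly $n$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $n$ be sufficiently large and $\eps\le1/14$. Suppose that a randomized algorithm makes at most $Q$ membership queries and, for every packing body $[0,\frac12]^n\subseteq K\subseteq[0,4]^n$, returns with probability at least $2/3$ a point of $K$ that maximizes $\sum_ix_i$ to within a factor $1-\eps$. Then
\[ Q=\Omega\left(\frac{n}{\log n}\cdot\min\Big\{\frac1{\eps^2},\frac n{\log n}\Big\}\right). \]
\end{theorem}

Together with the $\Ot(n^2)$ bound of \cite{LSV18}, \cref{thm:opt,thm:lower} show that linear optimization over packing bodies has randomized query complexity $\widetilde\Theta(n\min\{n,\eps^{-2}\})$. Our last result applies to any number of polymatroids. We do not know whether its dependence on $\eps$ or $k$ is optimal.

\begin{theorem}[Nearly linear weighted polymatroid intersection]\label{thm:poly}
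Let $f_1,\dots,f_k$, with $k\ge2$, be monotone submodular functions on $[n]$ that vanish on $\emptyset$, and let $w\in\R^n$. Suppose that all $w_i$ and all $f_a(\{i\})$ lie in $[1,M]$. There is an algorithm that, with probability at least $1-1/n$, returns a point of $\bigcap_aP(f_a)$ that maximizes $\ip wx$ to within a factor $1-\eps$. It uses $\Ot(k^2n/\eps^2)$ function evaluations.
\end{theorem}

\subsection{Previous Work}

The reduction from optimization to membership goes back to Yudin and Nemirovski \cite{YN76} and was developed by Gr\"otschel, Lov\'asz and Schrijver \cite{GLS88}. Lee, Sidford and Vempala \cite{LSV18} simulate a separation query with $\Ot(n)$ membership queries, by taking finite differences at a randomly perturbed point. Combined with a cutting plane method, this gives their $\Ot(n^2)$ bound. Random direction methods \cite{NS17} use few function values per step. Their bounds, however, grow with the squared product of a Lipschitz constant and a radius, which for packing bodies can be polynomial in $n$.

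Superlinear lower bounds are recent. The hard bodies of Vempala \cite{Vem26} are centrally symmetric parallelepipeds, so his theorem does not address packing bodies. Nearly quadratic lower bounds are also known for minimizing general convex functions from exact values \cite{Ker26,ZZQL26} and from bits of first-order information \cite{BKM25}.

Multiplicative weights algorithms for packing and covering assume an explicit matrix or an oracle that returns a whole row or column \cite{You01,GK07}. Koufogiannakis and Young \cite{KY14} use random updates of single coordinates in the explicit setting. For submodular minimization, Chakrabarty, Lee, Sidford and Wong \cite{CLSW17} and Axelrod, Liu and Sidford \cite{ALS20} sample one coordinate of a vector of constant sign by binary search on telescoping sums. We use their sampling technique in \cref{sec:poly} and a geometric form of it in \cref{sec:sample}. For the special case of unweighted matroid intersection, $\Ot(n/\eps)$ rank queries were known to suffice \cite{CLSSW19}.

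\begin{table}[h]
\centering
\begin{tabular}{|l||c|c|}
\hline
Problem & Previous & This paper\\
\hline\hline
Optimization over a packing body & $\Ot(n^2)$ \cite{LSV18} & $\Ot(n/\eps^2)$\\
\hline
Lower bound for the same problem & $\Omega(n)$ (folklore) & $\widetilde\Omega(n\min\{n,\eps^{-2}\})$\\
\hline
Mixed packing and covering & $\Ot(n^2)$ \cite{LSV18} & $\Ot(n/\eps^2)$\\
\hline
Weighted intersection of two polymatroids & $\Ot(n^2)$ \cite{LSW15} & $\Ot(n/\eps^2)$\\
\hline
\end{tabular}
\caption{Numbers of oracle calls for relative error $\eps$. The previous upper bounds depend at most polylogarithmically on $1/\eps$, so they remain preferable when $\eps\ll n^{-1/2}$.}
\end{table}

\subsection{Organization}
\Cref{sec:overview} describes the ideas, and \cref{sec:prelim} collects notation and standard facts. We prove \cref{thm:opt,thm:mixed} in \cref{sec:main}, \cref{thm:lower} in \cref{sec:lower}, and \cref{thm:poly} in \cref{sec:poly}. Two probabilistic lemmas are proved in \cref{sec:proofs}.

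\subsection{Overview}\label{sec:overview}

Suppose that $x>0$ lies outside $K$, and let $\ip ay\le1$ be the constraint at which the ray through $x$ leaves $K$. Since $K$ is down-closed, $a\ge0$, so the numbers $a_ix_i/\ip ax$ form a probability distribution. Learning this distribution costs about $n$ queries. Drawing one sample from it is much cheaper. We take a fine staircase that follows the ray and raises one coordinate at a time, in cyclic order. Binary search finds the step at which the staircase leaves $K$, and the direction of that step is the sample. The same procedure applies to $L$.

Our algorithm uses nothing else. If $x$ is noticeably outside $K$, it shrinks the sampled coordinate by a factor of about $1+\eps$. If $x$ is noticeably outside $L$, it enlarges the sampled coordinate. Progress towards a feasible point $y$ is measured by
\[ \sum_i\Big(\frac{y_i}{x_i}-1-\log\frac{y_i}{x_i}\Big). \]
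This is the Bregman divergence of the logarithmic barrier, so the algorithm is a stochastic version of Bregman's relaxation method \cite{Bre67}. The same regularizer is used for bandit problems \cite{FLLST16}. It suits our sampler because the expectation of $y_i/x_i$ is exactly $\ip ay/\ip ax$. Each step therefore gains $\Omega(\eps^2)$ regardless of the size of $a$, and the potential starts at $\Ot(n)$.

For the lower bound we hide about $\eps^{-2}$ random constraints with coefficients in $\{0,2\}$. A nearly optimal point must correlate with the coordinatewise majority of these constraints. Given the answers to any sequence of queries, the constraints remain independent, and this forces the algorithm to learn a constant fraction of all their bits. This style of argument is familiar from the information complexity of the majority function \cite{WZ12,BGW20}.

For polymatroids we run the method on the dual program, where the packing constraint is a sum of Lov\'asz extensions. Each step changes only a few level sets, so few function values need to be refreshed. The primal solution is read off from the total amount by which each covering constraint had to be repaired.

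\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Let $e_i$ be the $i$-th standard basis vector, $\one_k=e_1+\dots+e_k$, $\one_0=0$ and $\one=\one_n$. Inequalities, exponentials and logarithms of vectors are coordinatewise, and logarithms are natural. We allow exact real arithmetic and count only oracle calls.

\paragraph{Normalization.} For each $i$, binary search over the numbers $2^jr$ finds $a_i$ with $a_ie_i\in K$ and $2a_ie_i\notin K$ in $O(\log\log(4R/r))$ queries. We divide coordinate $i$ by $a_i$, which preserves all our assumptions on $K$, $L$ and $U$. The new body contains every $e_i$. By convexity and down-closedness,
\begin{equation}\label{eq:normal}
\tfrac1n\one\in K\subseteq[0,2]^n .
\end{equation}
We assume \eqref{eq:normal} throughout \cref{sec:main}.

\paragraph{Gauges.} Let $K$ be a packing body and $L$ a nonempty covering set with $0\notin L$. For $x\in\R^n_{>0}$ define
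\[ \varphi_K(x)=\min\{t>0:x\in tK\},\qquad \varphi_L(x)=\max\{t>0:x\in tL\}. \]
Both functions are finite, positive, nondecreasing and homogeneous of degree one. The function $\varphi_K$ is convex and $\varphi_L$ is concave. Moreover $x\in K$ if and only if $\varphi_K(x)\le1$, and $x\in L$ if and only if $\varphi_L(x)\ge1$.

For $C\in\{K,L\}$ put $\psi_C(s)=\log\varphi_C(e^s)$. This function is nondecreasing and satisfies $\psi_C(s+t\one)=\psi_C(s)+t$. Hence it is $1$-Lipschitz in the $\ell_\infty$ norm, and it is differentiable almost everywhere.

\begin{lemma}\label{lem:euler}
Let $y\in\R^n_{>0}$ and $z=e^s$. Wherever the derivatives exist,
\[ \sum_i\partial_i\psi_K(s)\frac{y_i}{z_i}\le\frac{\varphi_K(y)}{\varphi_K(z)}
\qquad\text{and}\qquad
\sum_i\partial_i\psi_L(s)\frac{y_i}{z_i}\ge\frac{\varphi_L(y)}{\varphi_L(z)}. \]
\end{lemma}
\begin{proof}
The sum for $C$ equals $\ip{\nabla\varphi_C(z)}y/\varphi_C(z)$. Homogeneity gives $\ip{\nabla\varphi_C(z)}z=\varphi_C(z)$, so $\ip{\nabla\varphi_C(z)}y$ is the value at $y$ of the tangent plane at $z$. Now use convexity or concavity.
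\end{proof}

\paragraph{Polymatroids.} Given $y\in\R^n_{\ge0}$, order $[n]$ by decreasing $y_i$, breaking ties by index. The \emph{greedy vector} $g$ of $f$ at $y$ has entries $g_i=f(S_i\cup\{i\})-f(S_i)$, where $S_i$ is the set of elements before $i$. We use the following theorem of Edmonds.

\begin{lemma}[\cite{Edm70}]\label{lem:greedy}
If $f$ is monotone and submodular with $f(\emptyset)=0$, then $g\in P(f)$ and $\ip yg=\max_{x\in P(f)}\ip yx$.
\end{lemma}

\paragraph{Probability.} The next two estimates are standard. Their proofs are in \cref{sec:proofs}.

\begin{lemma}\label{lem:cube}
Let $v$ be uniform on a set $A\subseteq\{-1,1\}^n$ of size $e^{-d}2^n$. Then $\|\E v\|_2^2\le2d$, and $\E\ip vx^2\le4(d+1)\|x\|_2^2$ for all $x\in\R^n$.
\end{lemma}

\begin{lemma}\label{lem:chernoff}
Let $X_1,\dots,X_T\in[0,b]$ be adapted to a filtration, and let $\mu_t$ be the expectation of $X_t$ given the past. For $\alpha\in(0,1]$ and $\ell>0$, with probability at least $1-e^{-\ell}$,
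\[ \sum_tX_t\le(1+\alpha)\sum_t\mu_t+\frac{2b\ell}{\alpha}. \]
\end{lemma}

\section{Packing and Covering with Membership Oracles}\label{sec:main}

\subsection{Sampling a coordinate of the normal}\label{sec:sample}

The gauges need not be smooth, so we perturb the point before taking finite differences, as in \cite{LSV18}. We use Laplace noise because it makes the error multiplicative. This matters since the ratios $y_i/x_i$ can be very large. We also shift the staircase by a random amount along the ray, which removes any need to locate the boundary exactly.

\begin{algorithm}[h]
\caption{$\Sample(C,x,\gamma)$. Takes $C\in\{K,L\}$, $x\in\R^n_{>0}$ and $\gamma\in(0,1)$. Returns an index in $[n]$.}\label{alg:sample}
\begin{algorithmic}[1]
\State $\rho\gets\gamma/(8n)$ and $\delta\gets\gamma\rho/(2n)$.
\State Draw $\xi_1,\dots,\xi_n$ with density $e^{-|t|/\rho}/(2\rho)$ and $\theta$ uniform on $[0,\delta)$, all independently.
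\State For integers $j=mn+k$ with $0\le k<n$, let $b_j=\log x+\xi+(\theta+m\delta)\one+\delta\one_k$.
\State By doubling from $j=0$ and then bisecting, find $j$ with exactly one of $e^{b_j},e^{b_{j+1}}$ in $C$.
\State \Return $(j\bmod n)+1$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:sample}
Let $i$ be the output of $\Sample(C,x,\gamma)$. For every $y\in\R^n_{>0}$,
\[ \E\,\frac{y_i}{x_i}\le e^{\gamma}\,\frac{\varphi_K(y)}{\varphi_K(x)}\quad\text{if }C=K,
\qquad\qquad
\E\,\frac{y_i}{x_i}\ge e^{-\gamma}\,\frac{\varphi_L(y)}{\varphi_L(x)}\quad\text{if }C=L. \]
The expected number of queries is $O\big(\log(n(2+|\log\varphi_C(x)|)/\gamma)\big)$.
\end{lemma}
\begin{proof}
Write $\psi=\psi_C$ and $s=\log x$. We have $b_{j+1}-b_j=\delta e_{(j\bmod n)+1}$ and $\psi(b_{j+n})=\psi(b_j)+\delta$. Thus $\psi(b_j)$ is nondecreasing in $j$ and unbounded in both directions, and membership in $C$ changes exactly once along the sequence. The index of the change satisfies
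\[ |j|\le n\big(|\psi(s)|+\|\xi\|_\infty\big)/\delta+3n, \]
and the search takes $O(\log(2+|j|))$ queries. Since $\E\|\xi\|_\infty\le n\rho\le1$, Jensen's inequality gives the query bound.

Next we compute the output distribution. Fix $\xi$. Almost surely no $\psi(b_j)$ is zero. In that case the output is $i$ exactly when the grid $-\theta+\delta\mathbb Z$ meets the interval
\[ \big(\psi(s+\xi+\delta\one_{i-1}),\ \psi(s+\xi+\delta\one_i)\big). \]
This interval has length at most $\delta$, so the probability of the event is its length divided by $\delta$. Since $\psi$ is Lipschitz, averaging over $\xi$ gives
\[ \Pr[i]=\frac1\delta\int_0^\delta\E\,\partial_i\psi(s+\xi+\delta\one_{i-1}+te_i)\,dt . \]
Each shift $\delta\one_{i-1}+te_i$ has $\ell_1$ norm at most $n\delta$. It therefore changes the density of $\xi$ by a factor between $e^{-n\delta/\rho}=e^{-\gamma/2}$ and $e^{\gamma/2}$. As $\partial_i\psi\ge0$,
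\begin{equation}\label{eq:law}
e^{-\gamma/2}\,\E\,\partial_i\psi(s+\xi)\le\Pr[i]\le e^{\gamma/2}\,\E\,\partial_i\psi(s+\xi).
\end{equation}

Let $z=e^{s+\xi}$ and $\beta=\|\xi\|_1$. Then $e^{-\beta}x\le z\le e^\beta x$, so $\varphi_C(z)$ is within a factor $e^\beta$ of $\varphi_C(x)$. By \cref{lem:euler}, almost surely,
\[ \sum_i\partial_i\psi_K(s+\xi)\frac{y_i}{x_i}\le e^{2\beta}\frac{\varphi_K(y)}{\varphi_K(x)},
\qquad
\sum_i\partial_i\psi_L(s+\xi)\frac{y_i}{x_i}\ge e^{-2\beta}\frac{\varphi_L(y)}{\varphi_L(x)} . \]
Finally, $\E e^{2\beta}=(1-2\rho)^{-n}\le e^{4n\rho}=e^{\gamma/2}$ and $\E e^{-2\beta}\ge e^{-2n\rho}\ge e^{-\gamma/2}$. Take expectations and apply \eqref{eq:law}.
\end{proof}

\subsection{A nearly linear algorithm for mixed packing and covering}

\begin{algorithm}[h]
\caption{$\PackCover(K,L,\eps)$. Takes a packing body satisfying \eqref{eq:normal} and a covering set. Returns a point of $L\cap(1+\eps)K$ or \fail.}\label{alg:main}
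\begin{algorithmic}[1]
\State If $0\in L$, \Return $0$. If $2\cdot\one\notin L$, \Return \fail.\label{line:trivial}
\State $\alpha\gets\eps/12$, \ $\eta\gets\alpha/2$, \ $T\gets\lceil8n\alpha^{-2}\log(2n/\alpha)\rceil$, \ $x\gets2\cdot\one$.
\For{$t=1$ to $T$}
  \If{$e^{-4\alpha}x\notin K$}
    \State $i\gets\Sample(K,x,\alpha)$ and $x_i\gets x_i/(1+\eta)$.\label{line:pack}
  \ElsIf{$e^{2\alpha}x\notin L$}
    \State $i\gets\Sample(L,x,\alpha)$ and $x_i\gets x_i/(1-\eta)$.\label{line:cover}
  \Else
    \State \Return $e^{2\alpha}x$.\label{line:return}
  \EndIf
\EndFor
\State \Return \fail.
\end{algorithmic}
\end{algorithm}

\paragraph{Description of \cref{alg:main}.} Line \ref{line:trivial} removes two easy cases. If $2\cdot\one\notin L$, then $K\cap L=\emptyset$ by \eqref{eq:normal}. After this line the gauge $\varphi_L$ is defined. Each iteration either takes a \emph{packing step} in line \ref{line:pack}, takes a \emph{covering step} in line \ref{line:cover}, or stops.

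\paragraph{Analysis of \cref{alg:main}.}
\begin{proof}[Proof of \cref{thm:mixed}]
A point returned in line \ref{line:return} lies in $L$ and in $e^{6\alpha}K\subseteq(1+\eps)K$.

We next bound the number of queries. Initially $\varphi_K(x)\le2n$ and $\varphi_L(x)\ge1$, and each step changes each gauge by a factor of at most $e^{2\eta}$. A packing step is taken only when $\varphi_K(x)>1$, and a covering step only when $\varphi_L(x)<1$. So every call to \Sample{} has $|\log\varphi_C(x)|\le\log(2n)+2\eta T$, and by \cref{lem:sample} it costs $O(\log(n/\eps))$ queries in expectation. Multiplying by $T$ and adding the cost of normalization gives the stated bound.

Now suppose that $x^*\in K\cap L$. Let $y=x^*+(\alpha/n)\one$. Then $y\in L$, and $y\in(1+\alpha)K$ by \eqref{eq:normal}. Hence $\varphi_L(y)\ge1$ and $\varphi_K(y)\le e^\alpha$. Define
\[ q_i=y_i/x_i,\qquad D=\sum_i(q_i-1-\log q_i)\ge0 . \]
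Initially every $q_i$ lies in $[\alpha/(2n),2]$, so $D\le n\log(2n/\alpha)$.

In a packing step $\varphi_K(x)>e^{4\alpha}$. By \cref{lem:sample} the sampled index satisfies $\E q_i\le e^{-2\alpha}\le1-\alpha$. The step multiplies $q_i$ by $1+\eta$, so the expected change in $D$ is
\[ \eta\,\E q_i-\log(1+\eta)\le\eta(1-\alpha)-\eta+\eta^2/2\le-\alpha^2/4 . \]
In a covering step $\varphi_L(x)<e^{-2\alpha}$, so $\E q_i\ge e^\alpha\ge1+\alpha$. The step multiplies $q_i$ by $1-\eta$, so the expected change in $D$ is
\[ -\eta\,\E q_i-\log(1-\eta)\le-\eta(1+\alpha)+\eta+\eta^2=-\alpha^2/4 . \]
Both estimates hold conditionally on the past. Since $D$ stays nonnegative, the expected number of steps is at most $4n\alpha^{-2}\log(2n/\alpha)\le T/2$. The algorithm fails only if it takes $T$ steps, which has probability at most $1/2$ by Markov's inequality.
\end{proof}

\subsection{From feasibility to optimization}

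\begin{proof}[Proof of \cref{thm:opt}]
Normalize $K$ once. Concavity and $U(0)\ge0$ give $U(x/t)\ge U(x)/t$ for $t\ge1$. Put $\lambda_0=U(\one/n)$ and $\opt=\max_KU$. By \eqref{eq:normal},
\[ \lambda_0\le\opt\le U(2\cdot\one)\le2n\lambda_0 . \]
If $\lambda_0=0$, return $0$. Otherwise let $\lambda_j=(1+\eps/2)^j\lambda_0$, and let $J=O(\eps^{-1}\log n)$ be the first index with $\lambda_J>2n\lambda_0$. Each $L_j=\{x\ge0:U(x)\ge\lambda_j\}$ is a covering set, and membership in it costs one evaluation of $U$.

To \emph{test} $j$, run $\PackCover(K,L_j,\eps/2)$ independently $O(\log(n/\eps))$ times. Abort any run that exceeds four times the bound on its expected number of queries. If $\lambda_j\le\opt$, each run returns a point with probability at least $1/4$. With a suitable number of runs, the test then finds a point except with probability $1/(nJ)$.

Now perform binary search on $\{0,\dots,J\}$. At the lower end we keep an index with a known point of $L_j\cap(1+\eps/2)K$, starting with $j=0$ and the point $\one/n$. At the upper end we keep $J$ or an index whose test found nothing. With probability at least $1-1/n$, the search ends with an index $j$ and a point $x\in L_j\cap(1+\eps/2)K$ such that $\opt<\lambda_{j+1}$. Then $x/(1+\eps/2)\in K$ has value at least $\opt/(1+\eps/2)^2\ge(1-\eps)\opt$. There are $O(\log(n/\eps))$ tests, which gives the query bound.
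\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

Let $k$ be the largest odd integer not exceeding $\min\{1/(192\eps^2),\,n/(800\log n)\}$. The hypotheses of \cref{thm:lower} ensure that $k\ge1$. Put $\mu=1/\sqrt{3k}$, so that $\eps\le\mu/8$. Draw $v_1,\dots,v_k$ independently and uniformly from $\{-1,1\}^n$, and define
\[ K_v=\{x\in[0,4]^n:\ip{\one+v_t}x\le n\text{ for all }t\in[k]\},\qquad S=v_1+\dots+v_k . \]
Since $0\le\one+v_t\le2\cdot\one$, this is a packing body containing $[0,\frac12]^n$. We first show that a good solution must correlate with $S$.

\begin{lemma}\label{lem:correlate}
With probability at least $5/6$, every $x\in K_v$ with $\ip\one x\ge(1-\eps)\max_{y\in K_v}\ip\one y$ satisfies $\ip Sx^2\ge n^2k/48$.
\end{lemma}
\begin{proof}
Let $\sigma_i$ be the sign of $S_i$, and let $z=\one-\sigma\in\{0,2\}^n$. We have $\E S_i^2=k$ and $\E S_i^4\le3k^2$, so H\"older's inequality gives $\E|S_i|\ge\sqrt{k/3}$. By symmetry among the $v_t$, $\E[v_{t,i}\sigma_i]=\E|S_i|/k\ge\mu$. Therefore
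\[ \E\ip{\one+v_t}z\le(1-\mu)n,\qquad\E\ip\one z=n . \]
Each of these inner products is a sum of $n$ independent terms in $[0,4]$. By Hoeffding's inequality, except with probability $(k+1)e^{-\mu^2n/128}\le1/6$,
\[ \ip{\one+v_t}z\le(1-3\mu/4)n\ \text{ for all }t,\qquad\ip\one z\ge(1-\mu/4)n . \]
On this event $z/(1-3\mu/4)$ lies in $K_v$, since $\mu\le1/\sqrt3$ keeps its coordinates below $4$. So the optimum is at least $(1+\mu/2)n$. Any $x$ as in the statement then has $\ip\one x\ge(1+\mu/4)n$. Summing the $k$ constraints gives
\[ \ip Sx\le kn-k\ip\one x\le-k\mu n/4=-n\sqrt{k/48}.\qedhere \]
\end{proof}

The next lemma shows that such a correlation is expensive.

\begin{lemma}\label{lem:info}
If a deterministic algorithm makes at most $Q$ membership queries to $K_v$ and returns $x\in[0,4]^n$, then $\E\ip Sx^2\le96nQ\log(k+1)+64nk$.
\end{lemma}
\begin{proof}
We may assume that all queries lie in $[0,4]^n$. Strengthen the oracle so that it returns the first $t$ whose constraint is violated, or reports that there is none. Let $\Pi$ be the sequence of answers. It determines $x$ and takes at most $(k+1)^Q$ values.

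Each answer is a conjunction of conditions that each involve a single $v_t$. Hence, given $\Pi$, the tuple $(v_1,\dots,v_k)$ is uniform on a product $A_1\times\dots\times A_k$. Write $|A_t|=e^{-d_t}2^n$. The probability of the observed transcript is $\exp(-\sum_td_t)$, so $\E\sum_td_t$ is the entropy of $\Pi$. In particular,
\begin{equation}\label{eq:entropy}
\E\sum_td_t\le Q\log(k+1).
\end{equation}

Let $m_t=\E[v_t\mid\Pi]$. For $s\ne t$, conditional independence gives $\E\ip{m_s}{m_t}=\E\ip{v_s}{v_t}=0$. By \cref{lem:cube},
\begin{equation}\label{eq:orth}
\E\Big\|\sum_tm_t\Big\|_2^2=\sum_t\E\|m_t\|_2^2\le2\,\E\sum_td_t .
\end{equation}
Using conditional independence again, together with \cref{lem:cube} and $\|x\|_2^2\le16n$,
\[ \E\big[\ip Sx^2\mid\Pi\big]
=\Big\langle\sum_tm_t,x\Big\rangle^2+\sum_t\mathrm{Var}\big(\ip{v_t}x\mid\Pi\big)
\le16n\Big\|\sum_tm_t\Big\|_2^2+64n\sum_t(d_t+1). \]
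Take expectations and apply \eqref{eq:entropy} and \eqref{eq:orth}.
\end{proof}

\begin{proof}[Proof of \cref{thm:lower}]
Fix the random seed so that the algorithm succeeds with probability at least $2/3$ over $v$. Replace any output outside $[0,4]^n$ by $0$. By \cref{lem:correlate}, $\ip Sx^2\ge n^2k/48$ with probability at least $1/2$. \Cref{lem:info} now gives
\[ n^2k/96\le96nQ\log(k+1)+64nk . \]
For large $n$ this implies $Q=\Omega(nk/\log(k+1))$. The theorem follows from the choice of $k$.
\end{proof}

\section{Weighted Polymatroid Intersection}\label{sec:poly}

We use the notation of \cref{thm:poly}, and write $\opt$ for the optimum. Since $e_1$ is feasible, $\opt\ge1$. Suppose that $y_1,\dots,y_k\in\R^n_{\ge0}$ satisfy $\sum_ay_a\ge w$, and let $g_a$ be the greedy vector of $f_a$ at $y_a$. For every feasible $x$, \cref{lem:greedy} gives $\ip wx\le\sum_a\ip{y_a}x\le\sum_a\ip{y_a}{g_a}$. Thus
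\begin{equation}\label{eq:dual}
F:=\sum_a\ip{y_a}{g_a}\ge\opt .
\end{equation}
Minimizing $F$ subject to $\sum_ay_a\ge w$ is a mixed packing and covering problem in $nk$ variables. The covering constraints are explicit, so we restore them exactly after each packing step. It is convenient to store the reciprocals $u_{ai}$ of the dual variables.

\subsection{The algorithm}

For a sufficiently large absolute constant $C_0$, set
\[ \alpha=\frac\eps4,\qquad\ell=\Big\lceil C_0\log\frac{nkM}\eps\Big\rceil,\qquad\eta=\frac\alpha{8\ell},\qquad T=\Big\lceil\frac{4nk\ell}{\alpha\eta}\Big\rceil,\qquad c_i=\frac k{w_i}. \]

\begin{algorithm}[h]
\caption{$\Intersect(f_1,\dots,f_k,w,\eps)$. Returns an approximately optimal point of $\bigcap_aP(f_a)$.}\label{alg:poly}
\begin{algorithmic}[1]
\State $u_{ai}\gets c_i$, \ $B_{ai}\gets c_i$ and $\Lambda_i\gets0$ for all $a,i$.
\For{$t=1$ to $T$}
  \State Let $y_{ai}$ be $1/u_{ai}$ rounded up to an integer power of $1+\alpha$.
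  \State Let $g_a$ be the greedy vector of $f_a$ at $y_a$, and let $F_t=\sum_a\ip{y_a}{g_a}$.
  \State Sample $(a,i)$ with probability $y_{ai}g_{ai}/F_t$, and set $u_{ai}\gets u_{ai}+\eta/y_{ai}$.\label{line:hit}
  \If{$u_{ai}>B_{ai}$}
    \State $B_{ai}\gets2B_{ai}$ and $u_{ai}\gets u_{ai}/2$.\label{line:halve}
  \EndIf
  \If{$\sum_b1/u_{bi}<w_i$}
    \State Find $\lambda\in(0,\min_bu_{bi})$ with $\sum_b1/(u_{bi}-\lambda)=w_i$.
    \State $u_{bi}\gets u_{bi}-\lambda$ for all $b\in[k]$, and $\Lambda_i\gets\Lambda_i+\lambda$.\label{line:repair}
  \EndIf
\EndFor
\State \Return $x$ with $x_i=\max\{\Lambda_i-2c_i,0\}\big/\big((1+\alpha)\eta H\big)$, where $H=\sum_t1/F_t$.
\end{algorithmic}
\end{algorithm}

\paragraph{Description of \cref{alg:poly}.} Line \ref{line:hit} is the packing step. The greedy vectors are never computed in full; \cref{lem:queries} explains how to sample from them. Line \ref{line:repair} repairs covering constraint $i$, and $\Lambda_i$ records the total repair. Line \ref{line:halve} discards part of $u_{ai}$ whenever it reaches a new scale, which pays for the sampling error at that scale. This device is modeled on the increasing learning rates used for high-probability bandit bounds \cite{ALNS17,LLWZ20}.

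Line \ref{line:hit} increases $u_{ai}$ by an amount between $\eta u_{ai}/(1+\alpha)$ and $\eta u_{ai}$. By induction, at the start and end of every iteration,
\begin{equation}\label{eq:inv}
\sum_b1/u_{bi}\ge w_i\qquad\text{and}\qquad1/w_i\le u_{ai}\le B_{ai}.
\end{equation}
For the lower bound on $u_{ai}$, note that line \ref{line:halve} leaves $u_{ai}>c_i/2\ge1/w_i$, and line \ref{line:repair} leaves each $1/u_{bi}\le w_i$. By \eqref{eq:dual} and \eqref{eq:inv}, every $F_t$ is at least $\opt$.

\subsection{Analysis}

\begin{lemma}\label{lem:feasible}
With probability at least $1-1/n$, all $B_{ai}$ stay at most $2^\ell c_i$ and the output lies in $\bigcap_aP(f_a)$.
\end{lemma}
\begin{proof}
Fix $(a,i)$. Let $X_t$ be the amount added to $u_{ai}$ in line \ref{line:hit} of iteration $t$, and let $A=\sum_tX_t$. If $g_a^t$ is the greedy vector in iteration $t$, the conditional expectation of $X_t$ is $\eta g^t_{ai}/F_t$. Put
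\[ G_{ai}=\sum_t\eta g^t_{ai}/F_t . \]
The vector $G_a/(\eta H)$ is a convex combination of greedy vectors, so it lies in $P(f_a)$.

We always have $u_{ai}\le c_i+A$. Hence $B_{ai}$ can exceed $2^\ell c_i$ only if $A>(2^\ell-1)c_i$. Since $g^t_{ai}\le M$ and $F_t\ge1$, we have $\E A\le\eta TM\le5nk\ell M/\alpha$. Also $c_i\ge1/M$. By Markov's inequality, $B_{ai}$ exceeds $2^\ell c_i$ with probability at most $5nk\ell M^2/(\alpha(2^\ell-1))$.

For each $j\in\{0,\dots,\ell\}$, apply \cref{lem:chernoff} to the variables obtained by replacing $X_t$ with zero whenever $B_{ai}>2^jc_i$ at the start of iteration $t$. By \eqref{eq:inv} these variables lie in $[0,\eta2^jc_i]$. The additive term in the lemma is therefore $2\eta2^jc_i\ell/\alpha=2^jc_i/4$. All $\ell+1$ inequalities hold except with probability $(\ell+1)e^{-\ell}$.

For large $C_0$, a union bound shows that with probability at least $1-1/n$ none of these failures occurs for any pair $(a,i)$. Assume this, and let $B=2^jc_i$ be the final value of $B_{ai}$. For this $j$ no $X_t$ was replaced, so
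\[ A\le(1+\alpha)G_{ai}+B/4 . \]
Let $W$ be the total amount removed from $u_{ai}$ in line \ref{line:halve}. If $j\ge1$, the last halving was applied to a value greater than $B/2$, so $W\ge B/4$. In all cases $W\ge(B-c_i)/4$. The final value of $u_{ai}$ is $c_i+A-W-\Lambda_i$, and it is positive. Hence
\[ \Lambda_i\le c_i+A-W\le(1+\alpha)G_{ai}+2c_i . \]
This gives $0\le x\le G_a/(\eta H)$ for every $a$. Since $P(f_a)$ is down-closed, it contains $x$.
\end{proof}

\begin{lemma}\label{lem:value}
If all $B_{ai}$ stay at most $2^\ell c_i$, then $\ip wx\ge(1-\eps)\opt$.
\end{lemma}
\begin{proof}
The potential $\Psi=\sum_{a,i}\log(u_{ai}/c_i)$ starts at zero and, by \eqref{eq:inv}, ends at most $nk\ell$. It changes in three ways.
\begin{itemize}
\item Line \ref{line:hit} increases it by at least $\log(1+\eta/(1+\alpha))\ge\eta/(1+\alpha+\eta)\ge(1-2\alpha)\eta$.
\item Line \ref{line:halve} decreases it by $\log2$, and is executed at most $nk\ell$ times.
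\item Line \ref{line:repair} decreases it by $\sum_b\log\frac{u_{bi}}{u_{bi}-\lambda}\le\sum_b\frac\lambda{u_{bi}-\lambda}=\lambda w_i$.
\end{itemize}
Therefore $\sum_iw_i\Lambda_i\ge(1-2\alpha)\eta T-2nk\ell$. Since $\sum_iw_ic_i=nk$ and $\alpha\eta T\ge4nk\ell$,
\[ \sum_iw_i(\Lambda_i-2c_i)\ge(1-3\alpha)\eta T . \]
Finally $H\le T/\opt$, so $\ip wx\ge\frac{1-3\alpha}{1+\alpha}\opt\ge(1-\eps)\opt$.
\end{proof}

\begin{lemma}\label{lem:queries}
\Cref{alg:poly} can be implemented with $O(T(k+\log n))$ function evaluations.
\end{lemma}
\begin{proof}
For each $a$ and each integer $m$, we maintain the value of $f_a$ on the level set
\[ S_{am}=\{i:y_{ai}\ge(1+\alpha)^m\}. \]
For each $a$ there are at most $n$ distinct nonempty level sets, so initialization takes at most $nk$ evaluations.

Call $S_{am}\setminus S_{a,m+1}$ a \emph{class}. The sum of $y_{ai}g_{ai}$ over this class telescopes to
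\[ (1+\alpha)^m\big(f_a(S_{am})-f_a(S_{a,m+1})\big). \]
We can therefore compute $F_t$, and sample a class with the correct probability, without any evaluation. The class is an interval in the greedy order. On it $y_{ai}$ is constant and $g_{ai}\ge0$, and the sum of $g_{ai}$ over any subinterval is a difference of two values of $f_a$. As in \cite{CLSW17,ALS20}, we repeatedly split the interval in half and choose a half with probability proportional to its sum. This produces the pair $(a,i)$ with $O(\log n)$ evaluations.

It remains to account for updates. Changing $\log u_{ai}$ by $\Delta$ alters at most $1+|\Delta|/\log(1+\alpha)$ level sets, each of which costs one evaluation. There are at most $k+2$ changes per iteration. The variables increase only in line \ref{line:hit}, so the total increase of their logarithms is at most $\eta T$. By \eqref{eq:inv} each $u_{ai}$ ends at least $c_i/k$, so the total decrease is at most $\eta T+nk\log k$. All updates together cost
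\[ (k+2)T+O\big((\eta T+nk\log k)/\alpha\big)=O(kT) \]
evaluations.
\end{proof}

\begin{proof}[Proof of \cref{thm:poly}]
Combine \cref{lem:feasible,lem:value,lem:queries}, and note that $T=O(nk\ell^2/\eps^2)$.
\end{proof}

\appendix
\section{Additional Proofs}\label{sec:proofs}

\begin{proof}[Proof of \cref{lem:cube}]
Let $v'$ be uniform on the whole cube. Then $\E e^{\ip z{v'}}\le e^{\|z\|_2^2/2}$ for all $z$. For any function $\phi$ on the cube, Jensen's inequality gives
\[ \E\phi(v)\le\log\E e^{\phi(v)}\le d+\log\E e^{\phi(v')} . \]
Taking $\phi(\cdot)=\ip m\cdot$ with $m=\E v$ yields $\|m\|_2^2\le d+\|m\|_2^2/2$, which is the first claim.

For the second claim we may assume $\|x\|_2=1$. If $Z$ is an independent standard Gaussian, then
\[ \E e^{\ip x{v'}^2/4}=\E e^{Z\ip x{v'}/\sqrt2}\le\E e^{Z^2/4}=\sqrt2 . \]
Taking $\phi(\cdot)=\ip x\cdot^2/4$ gives $\E\ip xv^2\le4(d+\log\sqrt2)$.
\end{proof}

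\begin{proof}[Proof of \cref{lem:chernoff}]
Let $\tau=\log(1+\alpha)$. By convexity, $e^{\tau X_t/b}\le1+\alpha X_t/b$. The conditional expectation of $e^{\tau X_t/b}$ is thus at most $e^{\alpha\mu_t/b}$, and
\[ \E\exp\Big(\frac\tau b\sum_tX_t-\frac\alpha b\sum_t\mu_t\Big)\le1 . \]
By Markov's inequality, $\sum_tX_t\le(\alpha/\tau)\sum_t\mu_t+b\ell/\tau$ with probability at least $1-e^{-\ell}$. Now use $\tau\ge\alpha/(1+\alpha)\ge\alpha/2$.
\end{proof}

\end{document}
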